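# Positivity of ℓ-adic monodromy cones, and SL(2)-asymptotics without an admissibility hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato, Nakayama and Usui proved SL(2)-orbit asymptotics for ℓ-adic sheaves whose local monodromy is admissible on a real cone, with respect to an isomorphism $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. Deligne's theory of weights verifies this hypothesis only in rational directions. We remove the hypothesis for all mixed sheaves with unipotent local monodromy on log smooth schemes over finite fields: for a suitable $\iota$, the asymptotics hold at every point and in every direction. This proves their monodromy-weight conjecture over log smooth bases, for a suitable $\iota$. The proof extracts positivity from non-vanishing on external products. The same device gives the non-strict Hodge–Riemann inequalities for algebraic cycles in every characteristic.

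## 1. Introduction

### 1.1 Setting

Let $k$ be a finite field, $\ell\ne\operatorname{char}k$ a prime, and $\Lambda=\overline{\mathbb Q}_\ell$. Fix $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$. The letter $\iota$ denotes an isomorphism $\Lambda\cong\mathbb C$. Log schemes are fs and of finite type over $k$. We freely replace $k$ by a finite extension and pass to étale neighbourhoods.

A *unipotent sheaf* is a smooth $\Lambda$-sheaf for the Kummer log étale topology with unipotent local monodromy at all closed points. Let $H$ be one, with a finite increasing filtration $W$. At a closed point $x$, let $V$ be its stalk and $\sigma=\sigma(x)=\operatorname{Hom}(\overline M_{\bar x},\mathbb R_{\ge0})$ the monodromy cone. Rational points of $\sigma$ act on $V$ by commuting nilpotent operators. Real points act once $\iota$ is chosen.

Write $M(N,W)$ for the relative monodromy filtration, and $\tau^\circ$ for the interior of a face $\tau$. Given $\iota$, call $H$ **$\mathbb Q$-admissible** at $x$ if there are $\sigma$-stable filtrations $W(\tau)$ on $V$ such that $W(0)=W$, $W(\sigma)$ is the filtration by Frobenius weights, and

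$$W(\tau)|_E=M\big(N,\,W(\tau')|_E\big),\qquad E=W(\tau'')_w, \tag{1}$$

for all faces $\tau''\subset\tau'\subset\tau$, all $w$, and all rational $N\in\tau^\circ$.

The category $\mathcal A^\iota_X$ of [KNU1] is defined by requiring (1) for all *real* $N\in\tau^\circ$, at all closed points. (No restriction on $\tau''$ is printed in [KNU1, 2.3]. One is needed, since otherwise their object $S_1$ is not admissible. The case $\tau''\subset\tau'$ is the one used to construct Deligne systems in [KNU2, §1].)

A point $\mu$ of the space of ratios $x_{[:]}$, which compactifies $\sigma^\circ/\mathbb R_{>0}$, is represented by a flag $0=\sigma_0\subsetneq\dots\subsetneq\sigma_n=\sigma$ and elements $N_j\in\sigma_j^\circ$. Let $Y$ be the grading of $V$ by the weights of a Frobenius lift. Call $\mu$ **regular** if $(V,(W(\sigma_j)),(N_j),Y)$ is a Deligne system [KNU1, 2.8].

At a regular point, Deligne's construction gives an action of $\mathbb G_m\times\mathrm{SL}(2)^n$ and commuting splittings $Y^j$ of $W(\sigma_j)$, with cocharacters $u_j$. Choose $g_j\in\overline M_{\bar x}$ vanishing on $\sigma_{j-1}$ but not on $\sigma_j$, and normalize $N_j(g_j)=1$. Let $\hat N_j$ be the component of $N_j$ of weight $0$ for $Y^1,\dots,Y^{j-1}$. For $N\in\sigma^\circ$ with $N(g_n)=1$, put

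$$y_j=N(g_j),\qquad t(N)=\prod_{j=1}^{n-1}u_j\big(\sqrt{y_{j+1}/y_j}\big).$$

The *SL(2)-asymptotics at $\mu$* is the statement

$$t(N)^{-1}\,N\,t(N)\longrightarrow \hat N_1+\dots+\hat N_n\qquad\text{as }[N]\to\mu. \tag{2}$$

### 1.2 Previous results

The main theorem of [KNU1], Theorem 5.3, proves (2) for all $\mu$, **assuming** $H\in\mathcal A^\iota_x$. The sequel [KNU2] refines it, and obtains asymptotics of Deligne splittings, regulators and heights. It keeps the same assumption.

In Hodge theory the corresponding assumption, in the pure case, is a theorem of Cattani and Kaplan [CK], proved using the polarization. An ℓ-adic sheaf comes with no positive form. Deligne [De, 1.8–1.9] treats rational $N$ by restricting to curves, but curves see only rational directions. That this is insufficient is pointed out in [KNU1, 4.8].

Changing $\iota$ does not formally close the gap. On the rank two object of [KNU1, 4.7], take $N_2=-(2+\sqrt2)N_1$. It is $\mathbb Q$-admissible, yet for every $\iota$ some interior point of the cone acts by zero.

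As far as I know, real admissibility in log rank at least two was not known for general pure sheaves, for any $\iota$.

### 1.3 New results

"Log smooth" means log smooth over $k$ with its trivial log structure. Let $X$ be log smooth, and let $U$ be the open set where its log structure is trivial. Call a filtered unipotent sheaf $(H,W)$ **mixed** if each $\mathrm{gr}^W_wH|_U$ is pure of weight $w$ for every $\iota$. Call it **pure** if only one $w$ occurs.

No condition on weights is imposed at the boundary. For example, take any lisse mixed sheaf on the complement of a normal crossings divisor, unipotent along the divisor, with its weight filtration.

**Theorem A.**

(a) *Let $H$ be $\mathbb Q$-admissible on any log point, with $\iota$ arbitrary. Then (2) holds at every regular $\mu$. For each flag, the irregular points are the zeros of a polynomial in $(N_1,\dots,N_n)$ which does not vanish when all $N_j$ are rational.*

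(b) *Mixed sheaves on log smooth schemes are $\mathbb Q$-admissible for every $\iota$. Given finitely many of them, $H_i$ on $X_i$, there is one $\iota$ such that $H_i\in\mathcal A^\iota_{X_i}$ for all $i$. For this $\iota$, every $\mu$ over every closed point is regular and satisfies (2).*

Part (a) contains [KNU1, Theorem 5.3], and its proof is theirs. The first sentence of (b) is essentially Deligne's. **The new content is the rest of (b).** It also makes the theorems of [KNU2] on monodromy systems apply to all these sheaves.

**Corollary B.** *Let $f:X\to S$ be projective, log smooth, vertical and saturated, with $S$ log smooth. There is $\iota$ such that, for all $m$, $R^mf_*\Lambda$ is an object of $\mathcal A^\iota_S$ of pure $W$-weight $m$.*

This is [KNU1, Conjecture 1.4] over such bases, for a suitable $\iota$.

Both results come from a positivity theorem. For $G$ pure of weight $w$, with stalk $V$ at $x$ filtered by Frobenius weights, put

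$$\Delta_{G,x}(N)=\prod_{r\ge1}\det\big(N^r:\mathrm{gr}_{w+r}V\to\mathrm{gr}_{w-r}V\big).$$

By (3) below, this polynomial is well defined up to a scalar, and is non-zero at rational points of $\sigma(x)^\circ$.

**Theorem C.** *Let finitely many such pairs $(G,x)$ be given, each with rational generators $N_1,\dots,N_m$ of $\sigma(x)$. For every $\varepsilon>0$ there is $\iota$ such that each non-zero coefficient $c$ of each polynomial*

$$\Delta_{G,x}\Big(\sum y_iN_i\Big)\Big/\Delta_{G,x}\Big(\sum N_i\Big)$$

*satisfies $|\arg\iota(c)|<\varepsilon$.*

The method also applies to ample cones.

**Theorem D.** *Let $X$ be a smooth connected projective variety of dimension $d$ over an algebraically closed field of characteristic $\ne\ell$, with ample class $\eta$. Let $2e\le d$, and let $\alpha\in H^{2e}(X,\mathbb Q_\ell(e))$ be the class of a cycle with rational coefficients, with $\eta^{d-2e+1}\alpha=0$. Then*

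$$(-1)^e\deg(\alpha^2\eta^{d-2e})\ge0.$$

*If $X$ satisfies the standard conjecture of Lefschetz type, then it satisfies the standard conjecture of Hodge type for numerical equivalence.*

The last statement applies to all abelian varieties, by Lieberman's theorem [Kl]. Earlier cases in positive characteristic include divisors (the Hodge index theorem) and abelian fourfolds [An].

**What is not proved.** In Theorem A(b), $\iota$ depends on the sheaves, and I do not show that every $\iota$ works. Every $\iota$ does work when the relevant coefficients in Theorem C are rational. The mixed characteristic monodromy-weight conjecture is not addressed. Theorem D does not assert strict positivity for homological equivalence.

**Sources of ideas.** Lemma 3.1 is an Euler characteristic form of the intersection complex of Cattani–Kaplan–Schmid [CKS] and Kashiwara–Kawai. Proposition 3.2 is modelled on Panov's criterion for mixed discriminants and on [HX]. Lemma 4.1 is in the spirit of Valiant's encoding of polynomials by permanents. Lemma 4.3 is related to [ET].

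## 2. Rational directions

In §§2–4, $X$ is log smooth and $x\in X(k)$.

A **box** is an étale neighbourhood $(T,o)$ of the origin in an affine space, with the log structure of the coordinates $t_i$. For a set of indices $I$, let $T_I=\{t_i=0\text{ for }i\in I\}$, regarded as a box in the remaining coordinates. Let $T_I^\circ$ be the open set where those coordinates are invertible. We shrink $T$ so that all $T_I$ are connected.

A unipotent sheaf $H$ on $T$ is the same as a lisse sheaf on $T^\circ_\emptyset$ that is tame and unipotent along the boundary. Its nearby cycles form a unipotent sheaf $\Psi_IH$ on $T_I$ (see [De, 1.7.8]), defined over $k$ by means of the roots of the $t_i$. It carries commuting maps $N_i:\Psi_IH\to\Psi_IH(-1)$ for $i\in I$. The functors $\Psi_I$ are exact, they satisfy $\Psi_{I\sqcup J}=\Psi_J\Psi_I$, and they do not change the stalk at $o$.

**Lemma 2.1.** *Let $N_1,\dots,N_m\in\sigma(x)$ be integral, with sum in $\sigma(x)^\circ$. There is a morphism from a box, $(T,o)\to(X,x)$, sending the standard generators of $\sigma(o)$ to the $N_i$.*

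*Proof.* Put $P=\overline M_{\bar x}$. Étale locally, $X$ is strict and étale over $\operatorname{Spec}k[P]\times\mathbb A^s$, with $x$ over the vertex and the origin. Pull back along the map from $\mathbb A^m$ given by $p\mapsto\prod t_i^{N_i(p)}$ on the first factor and by $0$ on the second. The origin maps to the vertex because $\sum N_i$ is interior. ∎

Deligne's theorem [De, 1.8.4–1.8.5] says that, for a mixed sheaf on a punctured curve, the Frobenius weight filtration at the puncture is $M(N,W)$. By Lemma 2.1 with $m=1$, for any mixed sheaf on $X$,

$$\text{the Frobenius weight filtration at }x\text{ is }M(N,W)\text{ for all rational }N\in\sigma(x)^\circ. \tag{3}$$

In particular, these weights are integers independent of $\iota$.

**Proposition 2.2.** *A mixed sheaf $H$ is $\mathbb Q$-admissible at $x$. Moreover, there are finitely many pairs $(G,z)$, with $G$ pure on a box and $z$ a closed point of it, with the following property. If none of the $\iota\Delta_{G,z}$ vanishes anywhere on $\sigma(z)^\circ$, then $H|_x\in\mathcal A_x^\iota$.*

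*Proof.* Apply Lemma 2.1 to integral generators $N_1,\dots,N_m$ of the rays of $\sigma(x)$, and pull $H$ back to $T$. Apply (3) at the closed points of $T_I^\circ$. It shows that

$$W^I=M\Big(\sum_{i\in I}c_iN_i,\,W\Big)$$

exists and is independent of $c_i\in\mathbb Q_{>0}$. By uniqueness of relative monodromy filtrations, it is a filtration of $\Psi_IH$ by lisse subsheaves. By (3), $(\Psi_IH,W^I)$ is mixed on $T_I$. On $V$, the filtration $W^I$ is therefore stable under all $N_i$. Each $N_i$ with $i\in I$ lowers it by two.

For a face $\tau$, put $I(\tau)=\{i:N_i\in\tau\}$ and $W(\tau)=W^{I(\tau)}$. The real (respectively rational) points of $\tau^\circ$ are the positive real (respectively rational) combinations of the $N_i$ with $i\in I(\tau)$.

Let $I''\subset I'\subset I$ correspond to $\tau''\subset\tau'\subset\tau$. The subsheaf

$$\mathcal E=\Psi_{I'\setminus I''}\big(W^{I''}_w\Psi_{I''}H\big)\subset\Psi_{I'}H$$

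is mixed for the filtration induced by $W^{I'}$, and its stalk is the space $E$ of (1). Choose a closed point $z\in T_I^\circ$, viewed as a point of the box $T_{I'}$. The Frobenius weight filtration of $\mathcal E$ at $z$ is induced by $W^I$.

Put $G_a=\mathrm{gr}_a^{W^{I'}}\mathcal E$, a pure sheaf on $T_{I'}$. The $N_i$ with $i\in I'$ act on it by zero. Hence (1) holds for $N=\sum_{i\in I}y_iN_i$ exactly when

$$\Delta_{G_a,z}\Big(\sum_{i\in I\setminus I'}y_iN_i\Big)\neq0\quad\text{for all }a.$$

For positive rational $y_i$ this follows from (3). The pairs $(G_a,z)$ give the second assertion. ∎

## 3. Non-vanishing and absence of cancellation

Let $G$ be a unipotent sheaf on a box $T$ of dimension $n$. Put $IC(G)=j_{!*}(G[n])[-n]$, where $j:T^\circ_\emptyset\to T$. Write $N_J=\prod_{i\in J}N_i$.

**Lemma 3.1.** *The sheaves $\mathcal H^aIC(G)|_{T_I^\circ}$ are lisse. In the Grothendieck group of lisse sheaves on $T_I^\circ$,*

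$$\sum_a(-1)^a\big[\mathcal H^aIC(G)|_{T_I^\circ}\big]=\sum_{J\subset I}(-1)^{|J|}\big[\Psi_IG/\ker N_J\big]. \tag{4}$$

*Proof.* We use induction on $|I|$, the empty case being trivial. Suppose $1\in I$. Let $\psi$ be the unipotent nearby cycle functor for $t_1$, shifted so that it is exact on perverse sheaves. Let $\mathcal P=j_{!*}(G[n])$. Since $\mathcal P$ is the intermediate extension of its restriction to $\{t_1\neq0\}$, the standard formula (see [Be]) gives

$$\mathcal P|_{T_1}[-1]=\ker\big(N:\psi\mathcal P\to\psi\mathcal P(-1)\big)$$

in the perverse category.

On $G$, the functor $\psi$ commutes with the $!$-extension and the $*$-extension across the other coordinate hyperplanes. This can be checked on strict henselizations, where $G$ is an iterated extension of constant sheaves. For the constant sheaf, both extensions are pulled back from the other coordinates, so are locally acyclic over the $t_1$-line.

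By exactness, $\psi\mathcal P$ is therefore the intermediate extension of $\Psi_1G[n-1]$. Intermediate extension is fully faithful and preserves monomorphisms and epimorphisms. So we obtain a distinguished triangle

$$IC(G)|_{T_1}\to IC(\Psi_1G)\to IC(\Psi_1G/\ker N_1)\to{}.$$

Apply the induction hypothesis to the last two terms. They give the terms of (4) with $1\notin J$ and $1\in J$, respectively. ∎

Call $(G,x)$ a **datum** if $G$ is pure of some weight $w$, and the largest Frobenius weight $w+R$ of its stalk $V$ has multiplicity one, with $R\ge1$. By (3), the smallest weight is $w-R$, also with multiplicity one.

Grade $V$ by a Frobenius lift, so that elements of $\sigma$ have degree $-2$. Let $v$ and $v'$ span the top and bottom pieces. Define a symmetric $R$-linear form $f$ on the rational span of $\sigma$ by

$$L_1\cdots L_R\,v=f(L_1,\dots,L_R)\,v'.$$

For a product $L$ of monodromy operators, $Lv\neq0$ means that the weight $w+R$ occurs in $V/\ker L$. This condition does not depend on the lift.

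**Proposition 3.2.** *For a datum and rational $L_1,\dots,L_m\in\sigma$, possibly on the boundary, the following are equivalent:*

1. $L_1\cdots L_mv\ne0$.
2. *For every $J\subset\{1,\dots,m\}$, the polynomial $(\sum_{j\in J}y_jL_j)^{|J|}v$ is not identically zero.*

*Proof.* Condition 1 implies condition 2, by looking at the coefficient of $\prod_{j\in J}y_j$.

For the converse, use induction on $m$, the case $m=0$ being trivial. Put $I=\{1,\dots,m\}$ and $L_J=\prod_{j\in J}L_j$. We may assume that $L_Jv\ne0$ for all proper subsets $J\subset I$, and that the $L_i$ are integral.

Choose an integral $L_0\in\sigma^\circ$. Pull $G$ back to a box with monodromies $L_0,L_1,\dots,L_m$, by Lemma 2.1. Then $\Psi=\Psi_IG$ is a lisse mixed sheaf on the curve $Z=T_I^\circ$, and its stalk at the puncture $o$ is $V$. Exactly one irreducible constituent $F$ of $\Psi$, counted with multiplicity, has the weight $w+R$ in its stalk at $o$.

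*The weight of $F$ on $Z$ is at least $w+m$.* By condition 2, there are positive integers $c_i$ such that $N=\sum_{i\in I}c_iL_i$ satisfies $N^mv\neq0$. Choose a Jordan basis for $N$ consisting of homogeneous vectors. A multiple of $v$ belongs to it, and begins a string of length $b+1$ with $b\ge m$. Thus $v$ has non-zero image in the graded piece of index $w+b$ of the monodromy filtration of $N$ centred at $w$. This filtration is the weight filtration $W^I$ of $\Psi$. So $F$ has weight $w+b$.

*The sheaf $F$ does not occur on the left of (4).* Since $Z$ has codimension $m\ge1$, the support condition gives $\mathcal H^aIC(G)|_Z=0$ for $a\ge m$. By Gabber's purity theorem [BBD, 5.3.2], $\mathcal H^aIC(G)$ has weights at most $w+a$. So all weights on the left are less than $w+m$.

The multiplicity of $F$ in $\Psi/\ker L_J$ is $1$ if $L_Jv\ne0$, and $0$ otherwise. By (4), the alternating sum of these multiplicities is zero. They equal $1$ for all proper $J$, hence also for $J=I$. ∎

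Let $f_a$ be symmetric $R_a$-linear forms on spaces $E_a$, for $1\le a\le n$, and put $R=\sum R_a$. For $L_i=(L_{ia})_a\in\bigoplus E_a$, define

$$(f_1*\dots*f_n)(L_1,\dots,L_R)=\sum_\phi\prod_a f_a\big((L_{ia})_{i\in\phi^{-1}(a)}\big). \tag{5}$$

Here $\phi$ runs over the maps $\{1,\dots,R\}\to\{1,\dots,n\}$ with $|\phi^{-1}(a)|=R_a$.

**Corollary 3.3 (no cancellation).** *Let the $f_a$ be the forms of data $(G_a,x_a)$, and let all $L_{ia}$ be rational points of $\sigma(x_a)$. If one term of (5) is non-zero, then the sum is non-zero.*

*Proof.* The external product of the $G_a$ is a datum on the product of the log schemes. Its cone is $\prod\sigma(x_a)$, its top vector is $v=\bigotimes v_a$, and its form is (5).

Suppose the term of $\phi$ is non-zero. For $J\subset\{1,\dots,R\}$, put $J_a=J\cap\phi^{-1}(a)$. One multigraded component of $(\sum_{i\in J}y_iL_i)^{|J|}v$ is a positive integer times

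$$\bigotimes_a\Big(\sum_{i\in J}y_iL_{ia}\Big)^{|J_a|}v_a.$$

Each factor is a non-zero polynomial, because $\prod_{i\in J_a}L_{ia}v_a\ne0$. Now apply Proposition 3.2. ∎

## 4. Positivity

The following identity turns sums of products of ratios into values of (5).

**Lemma 4.1.** *Let $f_a$ be any symmetric forms as above, with $R_a\ge1$. Choose $A_a,B_a,K_{a,2},\dots,K_{a,R_a}\in E_a$. Put $\lambda_a(L)=f_a(L,K_{a,2},\dots,K_{a,R_a})$, assume $\lambda_a(B_a)\ne0$, and put $z_a=\lambda_a(A_a)/\lambda_a(B_a)$. Then the value of $f_1*\dots*f_n$ on the $R$ vectors*

$$\text{all }K_{a,i},\qquad A_a+B_{a+1}\quad(1\le a<n),\qquad \sum_{j=1}^n c_jA_j$$

*is*

$$\prod_a\lambda_a(B_a)\cdot\sum_{j=1}^n c_j\,z_1z_2\cdots z_j. \tag{6}$$

*Proof.* In a non-zero term of (5), each $K_{a,i}$ is assigned to $a$. This leaves one place in each factor. Suppose the last vector is assigned to $j$. Then $A_a+B_{a+1}$ must be assigned to $a$ for $a<j$, and to $a+1$ for $a\ge j$. The resulting term is $c_j\prod_{a\le j}\lambda_a(A_a)\prod_{a>j}\lambda_a(B_a)$. ∎

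An **elementary ratio** is a quotient

$$f(A,K_2,\dots,K_R)\big/f(B,K_2,\dots,K_R)$$

of two non-zero values, where $f$ is the form of a datum and all arguments are rational points of its closed cone. Let $\Gamma\subset\Lambda^\times$ be generated by the elementary ratios of all data over finite extensions of $k$.

**Proposition 4.2.**

(i) *No non-empty sum of elements of $\Gamma$ is zero.*

(ii) *For a datum, let $L_0\in\sigma^\circ$ and $L_1,\dots,L_R\in\sigma$ be rational. Then $f(L_1,\dots,L_R)/f(L_0,\dots,L_0)\in\Gamma\cup\{0\}$.*

*Proof.* (i) The set of elementary ratios contains $1$ and is closed under inversion. Given $\gamma_1,\dots,\gamma_s\in\Gamma$, write each of $\gamma_1,\gamma_2/\gamma_1,\dots,\gamma_s/\gamma_{s-1}$ as a non-empty product of elementary ratios. Concatenating gives a sequence $z_1,\dots,z_n$ with

$$\sum_i\gamma_i=\sum_jc_jz_1\cdots z_j,$$

where $c_j\in\{0,1\}$ are not all zero. By Lemma 4.1, this is a non-zero multiple of a sum (5) which has a non-zero term. Corollary 3.3 shows that it is non-zero.

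(ii) By (3), $L_0^Rv\neq0$. Hence replacing one $L_i$ by $L_0$ preserves condition 2 of Proposition 3.2. Starting from a non-zero value, replace the arguments by $L_0$ one at a time. Each step multiplies the value by an elementary ratio. ∎

**Lemma 4.3.** *Let $\Gamma\subset\Lambda^\times$ be any subgroup satisfying Proposition 4.2(i). For $\gamma_1,\dots,\gamma_n\in\Gamma$ and $\varepsilon>0$, there is $\iota$ with $|\arg\iota(\gamma_i)|<\varepsilon$ for all $i$.*

*Proof.* We may assume that the $\gamma_i$ generate $\Gamma$. Let $K$ be the algebraic closure of $\mathbb Q(\Gamma)$ in $\Lambda$.

*Step 1: a positive place.* Let $S\subset K^\times$ consist of the quotients of two non-empty sums of elements of $\Gamma$. It contains $\mathbb Q_{>0}$ and is closed under sums and products. Put

$$A=\{a\in K:\ r+a\in S\text{ and }r-a\in S\text{ for some integer }r\ge1\}.$$

This is a $\mathbb Q$-algebra, because

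$$2(rs\pm ab)=(r+a)(s\pm b)+(r-a)(s\mp b).$$

The subsemiring $A_+=(A\cap S)\cup\{0\}$ contains $\mathbb Q_{\ge0}$, does not contain $-1$, and satisfies $A=\mathbb Z+A_+$. For any such semiring, the Krivine–Kadison–Dubois theorem [Ma, §5.4] gives a ring homomorphism $\chi:A\to\mathbb R$ with $\chi(A_+)\ge0$.

By Chevalley's extension theorem, $\chi$ extends to $\chi:O\to\mathbb C$, where $O$ is a valuation ring of $K$ with maximal ideal $\ker\chi$.

Put $\Gamma_0=\Gamma\cap O^\times$. For $\gamma\in\Gamma_0$, both $b=1/(1+\gamma)$ and $1-b$ lie in $A_+$. From $\chi(b)\chi(\gamma)=\chi(1-b)$ and $\chi(\gamma)\ne0$, we get $\chi(\gamma)\in\mathbb R_{>0}$.

*Step 2: Hahn series.* The value group $D=K^\times/O^\times$ is divisible and torsion-free. So $\Gamma/\Gamma_0$ is free, and $\Gamma=\Gamma_0\times\Gamma_1$ for some $\Gamma_1$. Since $O^\times$ is divisible, the projection $O^\times\times\Gamma_1\to O^\times$ extends to $K^\times$. The kernel of an extension gives a section $s:D\to K^\times$ whose image contains $\Gamma_1$.

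The field $K$ is henselian with residue characteristic zero. It therefore contains a copy $\kappa$ of its residue field, and is an immediate extension of $\kappa(s(D))$. Maximal immediate extensions are unique in residue characteristic zero [Kap]. Hence there is an embedding

$$K\hookrightarrow\kappa((t^D))\subset\mathbb C((t^D))$$

which sends $s(d)$ to $t^d$ and induces $\chi$ on residue fields. Every element of $\Gamma$ then has a positive real leading coefficient.

*Step 3: transfer to $\mathbb C$.* The field $\mathcal R=\mathbb R((t^D))$ is real closed, and $\mathbb C((t^D))=\mathcal R[\sqrt{-1}]$. Let $Z\subset\mathbb A^n_{\mathbb Q}$ be the irreducible variety with generic point $(\gamma_i)$. Fix a rational $\delta$ with $0<\delta<\varepsilon$. By Step 2, $Z$ has a point $(z_i)$ over $\mathcal R[\sqrt{-1}]$ with

$$|\operatorname{Im}z_i|<\delta\operatorname{Re}z_i\quad\text{for all }i.$$

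By Tarski's transfer principle, these inequalities define a non-empty open subset of $Z(\mathbb C)$.

There are countably many proper closed $\mathbb Q$-subvarieties of $Z$, and each is nowhere dense in $Z(\mathbb C)$. By Baire's theorem, our open set contains a point outside all of them. This point is an embedding $\mathbb Q(\Gamma)\to\mathbb C$ with $|\arg\gamma_i|<\varepsilon$. It extends to an isomorphism $\Lambda\cong\mathbb C$. ∎

**Proof of Theorem C.** Let $G$ be pure of weight $w$, and grade its stalk $V=\bigoplus V_s$ by a Frobenius lift. Put $d=\sum_{s>w}\dim V_s$. If $d=0$, then $\Delta_{G,x}=1$.

Otherwise $(\bigwedge^dG,x)$ is a datum, with top line $\det V_{>w}$ and bottom line $\det V_{<w}$. Let $f$ be its form. We claim that

$$f(N,\dots,N)=c\,\Delta_{G,x}(N)\quad\text{for some }c\neq0. \tag{7}$$

Both sides are defined for every endomorphism $N$ of $V$ of degree $-2$. Under conjugation by $(g_s)\in\prod\mathrm{GL}(V_s)$, both are multiplied by $\prod_{s<w}\det g_s/\prod_{s>w}\det g_s$. By the Lefschetz decomposition, the dense open set $\{\Delta_{G,x}\ne0\}$ is a single orbit. So the two sides are proportional. The constant is non-zero by (3) applied to $\bigwedge^dG$.

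Take $L_0=\sum N_i$. By (7) and Proposition 4.2(ii), each non-zero coefficient in Theorem C is a positive integer times an element of $\Gamma$. Apply Lemma 4.3 to these finitely many elements. ∎

## 5. Proofs of Theorem A and Corollary B

**Theorem A(a).** Fix a flag. Elements of the span of a face $\tau$ lower $W(\tau)$ by two, since rational interior points span $\tau$. Frobenius rescales each rational $N\in\tau^\circ$, so it preserves $W(\tau)=M(N,W)$. Hence $Y$ is compatible with all $W(\tau)$.

The only remaining axiom of a Deligne system is (1) for $N_j$ and $\sigma_i\subset\sigma_{j-1}\subset\sigma_j$, where $i<j$. It says that finitely many determinants are non-zero. Their product is the required polynomial.

For regular $\mu$ we follow [KNU1, 5.4–5.5]. An element of the span $\sigma_{j,\mathbb R}$ is a morphism from the Deligne system $(V,(W(\sigma_i))_{i\ge j},(N_i)_{i>j},Y)$ to its Tate twist. By functoriality of Deligne's splittings, it has weight $-2$ for $Y^i$ when $i\ge j$. For $i<j$ its weights are at most $0$.

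Choose complements $\sigma_{j,\mathbb R}=\sigma_{j-1,\mathbb R}\oplus C_j$, and write $N=\sum y_jn_j$ with $n_j\in C_j$. As $[N]\to\mu$, we have $y_{j+1}/y_j\to0$, and $N/y_j\to N_j$ modulo $\sigma_{j-1,\mathbb R}$. So $n_j$ tends to the $C_j$-component of $N_j$.

Conjugation by the factors of $t(N)^{-1}$ with $i\ge j$ turns $y_jn_j$ into $n_j$. In the limit, the other factors kill every component of negative weight for one of $Y^1,\dots,Y^{j-1}$. Elements of $\sigma_{j-1,\mathbb R}$ have weight $-2$ for $Y^{j-1}$, so the surviving component is $\hat N_j$. Summing over $j$ gives (2). ∎

**Theorem A(b).** The first sentence is part of Proposition 2.2.

Cover $X_i$ by finitely many étale toric charts, and stratify them by the torus orbits. On each stratum, $H_i$ is given by a filtered lisse sheaf with commuting monodromy operators. So the isomorphism type of $(V,W)$ with its cone action is constant on each geometric component of a stratum. Condition (1) depends only on this type and on $\iota$. It therefore suffices to treat finitely many closed points.

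Proposition 2.2 now supplies finitely many pairs $(G,z)$. Apply Theorem C to them with $\varepsilon=\pi/2$. Each normalized polynomial $\iota\Delta_{G,z}$ has positive real part when all its variables are positive. So it has no zero on $\sigma(z)^\circ$, and $H_i\in\mathcal A^\iota_{X_i}$. Every $\mu$ is then regular, and (a) gives (2). ∎

**Corollary B.** Since $S$ is log regular and $f$ is proper and log smooth, $R^mf_*\Lambda$ is smooth [Na, Theorem 13.1].

By proper base change [Na, Theorem 6.1], its stalk at $s$ is the cohomology of the log geometric fibre. As $f$ is saturated, the underlying scheme of that fibre is $X_{\bar s}$, on which local monodromy acts trivially. It also acts trivially on the higher direct images of $\mathbb Z/\ell^n$ from the log étale to the étale site of the fibre. Indeed these are $\bigwedge^b(\overline M^{\rm gp}/\ell^n)(-b)$ [KN, Theorem 2.4]. By the Leray spectral sequence, local monodromy is unipotent.

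Where the log structure of $S$ is trivial, verticality makes $f$ smooth and projective. So $R^mf_*\Lambda$ is pure of weight $m$ there [De]. Apply Theorem A(b) to these finitely many sheaves. ∎

## 6. Proof of Theorem D

This section uses only Lemma 4.1 and the weak and hard Lefschetz theorems [De, 4.1.1]. Cohomology has coefficients in $\Lambda$, and we omit Tate twists.

**Mixed hard Lefschetz.** Let $P$ be smooth and projective of dimension $D$, and let $M_1,\dots,M_r$ be rational ample classes. Then

$$M_1\cdots M_r:H^{D-r}(P)\to H^{D+r}(P)\quad\text{is bijective.} \tag{8}$$

To see this, take a smooth complete intersection $Z$ of multiples of $M_2,\dots,M_r$. It has dimension $D-r+1$. Up to a scalar, the map is restriction to $Z$, followed by $M_1$, followed by the Gysin map. The outer maps are bijective by weak Lefschetz, and the middle one by hard Lefschetz.

**Reduction to the middle degree.** We may assume $e\ge1$. Cut $X$ by $d-2e$ general members of a multiple of $\eta$. The Gysin map from degree $2e+2$ of the section is injective, so $\eta\alpha$ restricts to zero. We may thus assume $d=2e$ and $\eta\alpha=0$. Write $\alpha^2=a\eta^{2e}$, with $a\in\mathbb Q$.

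Let $Q$ be a smooth quadric of dimension $2e$, with hyperplane class $\eta'$. Let $\beta$ be the difference of the two classes of $e$-planes. Then $\eta'\beta=0$ and $\beta^2=b\,\eta'^{2e}$, where $b=(-1)^e$.

We must show $ab\ge0$. Suppose $ab<0$, and choose $\rho\in\Lambda$ with $\rho^2=a/b$. Then $F=\mathbb Q(\rho)$ is imaginary quadratic, and we embed it in $\mathbb C$.

On $X\times Q$, put $h=\eta+\eta'$ and $v=\alpha+\rho\beta\neq0$. We have $h^{2e+1}v=0$ and

$$\alpha\beta v=h^{2e}(a\beta+\rho b\,\alpha)=\rho b\,h^{2e}v.$$

**A projective bundle.** The Chern character identifies rational $K_0$ with the rational Chow ring. So some class in $K_0(X\times Q)$ has Chern character $t\alpha\beta$, with $t$ a positive integer.

Every class in $K_0$ of a projective variety has the form $[\mathcal E]-n$, with $\mathcal E$ a vector bundle. Indeed, for a bundle $\mathcal F$, a surjection $\mathcal O(-r)^{i}\to\mathcal F$ expresses $-[\mathcal F]$ as a bundle minus $i[\mathcal O(-r)]$. A subbundle inclusion $\mathcal O(-r)\subset\mathcal O^j$ expresses $-[\mathcal O(-r)]$ as a bundle minus $j$.

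Hence there is a bundle $\mathcal E$ of rank $n\ge4e$ with $\mathrm{ch}(\mathcal E)=n+t\alpha\beta$. Its total Chern class is $\exp(s\alpha\beta)$, for some $s\in\mathbb Q^\times$.

Let $P$ be the bundle of lines in $\mathcal E$, and $\xi=c_1(\mathcal O(1))$. Multiply the relation $\sum c_i(\mathcal E)\xi^{n-i}=0$ by $v$. Since $\alpha^2\beta^2v=0$ for degree reasons, we obtain

$$h^{2e+1}v=0,\qquad \xi^nv=\theta\,h^{2e}\xi^{n-2e}v,\qquad\theta=-s\rho b\in F\setminus\mathbb R. \tag{9}$$

Put $R=2e+n-1$ and $v'=h^{2e}\xi^{n-1}v$. Then $\dim P=2e+R$. By (9), $\xi^Rv=\theta v'$, and $h^i\xi^{R-i}v=0$ for $i\neq0,2e$. Also $hv'=\xi v'=0$.

So there is an $F$-valued symmetric form $f$ on $\mathbb Qh\oplus\mathbb Q\xi$ with

$$L_1\cdots L_Rv=f(L_1,\dots,L_R)v'.$$

It takes the values $1$ on $h^{2e}\xi^{n-1}$, $\theta$ on $\xi^R$, and $0$ on the other monomials. Every product of $R+1$ such classes kills $v$.

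Choose a positive integer $u$ such that $B=uh+\xi$ is ample, and put $A=B+h$. Then

$$z=\frac{f(A,B,\dots,B)}{f(B,\dots,B)}=1+\frac{\binom{R-1}{2e-1}u^{2e-1}}{\binom R{2e}u^{2e}+\theta}$$

is not real. So for some $m$, the origin lies in the interior of the convex hull of $z,z^2,\dots,z^m$.

**The contradiction.** Work on $P^m$, and write $A_j,B_j$ for the pullbacks of $A,B$ from the $j$-th factor. For classes $M_i$ in their rational span,

$$M_1\cdots M_{Rm}\,v^{\otimes m}=f^{*m}(M_1,\dots,M_{Rm})\,(v')^{\otimes m}.$$

Let $M_1,\dots,M_{Rm-1}$ be the vectors of Lemma 4.1 other than the last, with every $K_{j,i}=B_j$. They are nef, and $M=\sum B_j$ is ample. For rational $\delta\ge0$, put

$$w_j(\delta)=f^{*m}(M_1+\delta M,\dots,M_{Rm-1}+\delta M,\,A_j)\in F.$$

By (6), $w_j(0)=f(B,\dots,B)^mz^j$. So for a small rational $\delta>0$, the origin is still interior to the convex hull of the $w_j(\delta)$. Thus $\sum c_jw_j(\delta)=0$ has a solution with all $c_j>0$.

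Since $F\otimes_{\mathbb Q}\mathbb R=\mathbb C$, this equation amounts to two linear equations with rational coefficients. It therefore has a solution with all $c_j\in\mathbb Q_{>0}$.

The $Rm$ classes $M_i+\delta M$ and $\sum c_jA_j$ are rational and ample. Their product kills the non-zero class $v^{\otimes m}$, which has degree $2em=\dim P^m-Rm$. This contradicts (8), and proves the inequality.

**Numerical equivalence.** Return to general $d$. Let $\mathsf A^e$ be the rational span of the cycle classes of codimension $e$, and let $\equiv$ denote numerical equivalence. The Lefschetz standard conjecture implies that $\eta^{d-2e}:\mathsf A^e\to\mathsf A^{d-e}$ is bijective for all $2e\le d$ [Kl]. So each $\alpha\in\mathsf A^e$ can be written $\alpha=\alpha_0+\eta\gamma$, with $\alpha_0\in\mathsf A^e$ primitive and $\gamma\in\mathsf A^{e-1}$.

Suppose $\eta^{d-2e+1}\alpha\equiv0$. Then $\gamma$ is orthogonal to $\eta^{d-2e+2}\mathsf A^{e-1}=\mathsf A^{d-e+1}$. So $\gamma\equiv0$ and $\alpha\equiv\alpha_0$, and the inequality holds for $\alpha$.

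Suppose equality holds. By semidefiniteness, $\eta^{d-2e}\alpha_0$ is orthogonal to all primitive classes in $\mathsf A^e$. By primitivity, it is also orthogonal to $\eta\mathsf A^{e-1}$. Thus $\alpha_0$ is orthogonal to $\eta^{d-2e}\mathsf A^e=\mathsf A^{d-e}$, and $\alpha\equiv0$. ∎
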